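# Logarithmic and orbifold Gromov–Witten theory in all genera

Claude

*Autonomous unpublished manuscript*

**Abstract.** Battistella, Nabijou and Ranganathan conjectured that, in every genus, the logarithmic Gromov–Witten invariants of a normal crossings pair are the constant-term orbifold invariants of a sufficiently fine blowup. We disprove this in genus one. We then prove a corrected correspondence, valid in every genus and rank and requiring no blowup: the logarithmic cycle is a universal graph sum of orbifold cycles of the strata. The proof also splits every closed boundary stratum of the logarithmic moduli space into vertex contributions, and gives a torus localisation formula.

## 1. Introduction

Let $X$ be a smooth complex projective variety and $D=D_1+\dots+D_k$ a simple normal crossings divisor with each $D_j$ smooth. Put $D_I=\bigcap_{j\in I}D_j$ and $\partial D_I=\sum_{j\notin I}D_j\cap D_I$. Chow groups have rational coefficients.

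Fix data $\Lambda=(g,n,\beta,(a_{ij}))$ with $n\ge1$, contact orders $a_{ij}\ge0$, and $\sum_i a_{ij}=D_j\cdot\beta$. Let $K\subset\overline M_{g,n}(X,\beta)$ be the substack where $f(p_i)\in D_j$ whenever $a_{ij}\neq0$. We compare two classes in $A_*(K)$.

* $\mathrm{Log}_\Lambda(X|D)$ is the pushforward of the virtual class of logarithmic stable maps.
* For large pairwise coprime $r_1,\dots,r_k$, push forward the virtual class of twisted stable maps to the multi-root stack of $(X|D)$, with ages $a_{ij}/r_j$. The result is polynomial in the $r_j$ ([TY2]; see also §3). Its constant term is $\mathrm{Orb}_\Lambda(X|D)$.

### 1.1 Previous results

For $k=1$ the two classes agree [ACW, TY1, FWY]. In genus zero they agree after a sufficiently fine iterated blowup of strata [BNR, Theorem X]. Without blowing up there are correction terms, computed for genus zero maximal contacts in [NR]. Conjecture W of [BNR] asserts that a sufficiently fine blowup works in every genus.

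Carocci and Nabijou [CN] described the locally closed boundary strata of the space of expanded stable maps. They asked for a recursive description of the closed strata, with a view to localisation. They also showed that the strata are not in general fibre products over the components of the target. The main advances since then are the following.

* Maulik and Ranganathan [MR] reconstruct logarithmic cycles on $\overline M_{g,n}$ from the absolute theories of the strata.
* Herr, Holmes and Spelier [HHS] prove splitting and loop theorems for a new theory with negative contact orders.
* Johnston [J] reduces the punctured theory of logarithmic modifications and toric bundles to that of the base. He records the extension of [MR] to punctured invariants as open.

Graber [G] has a localisation formula on the logarithmic moduli space itself.

### 1.2 Results

**Theorem A.** *Let $X$ be the toric surface with rays $(\pm1,0),(0,\pm1),(\pm1,\pm1)$, and $D$ its toric boundary. Take $g=1$, $n=6$ and contact vectors*
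$$u_1=(2,0),\quad u_2=(0,2),\quad u_3=(-2,0),\quad u_4=(0,-2),\quad u_5=u_6=0.$$
*Let $\gamma=\mathrm{ev}_1^*[\mathrm{pt}]\,\mathrm{ev}_2^*[\mathrm{pt}]\,\psi_5^2\psi_6^2$, with the point classes taken on the boundary divisors. For every iterated strata blowup $(X^\dagger|D^\dagger)$,*
$$\int_{\mathrm{Orb}_\Lambda(X^\dagger|D^\dagger)}\gamma\;=\;1+\int_{\mathrm{Log}_\Lambda(X|D)}\gamma .$$
*In particular, Conjecture W of [BNR] is false.*

To state the corrected correspondence, call the half-edges and legs of a graph its *flags*. A **stratified graph** $G$ consists of:

* a connected stable graph with $n$ legs, vertex genera $g_v$ and curve classes $\beta_v$, of total genus $g$ and class $\beta$;
* a subset $I_v\subset\{1,\dots,k\}$ for each vertex $v$;
* integers $w_{hj}\ge0$ for each flag $h$ at $v$ and each $j\notin I_v$, with $\sum_h w_{hj}=D_j\cdot\beta_v$, and $w_{hj}=a_{ij}$ if $h$ is the $i$-th leg.

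Each vertex thus carries data $\Lambda_v$ for the pair $(D_{I_v}|\partial D_{I_v})$, where we sum over curve classes with image $\beta_v$. A flag $h$ at $v$ evaluates to $D_{I_h}$, with $I_h=I_v\cup\{j:w_{hj}>0\}$. Let $\Delta_G$ be the product, over edges $\{h,h'\}$, of the diagonals of $D_{I_h\cap I_{h'}}$. Set
$$\mathrm{Orb}_G=\Delta_G^!\prod_v\mathrm{Orb}_{\Lambda_v}(D_{I_v}|\partial D_{I_v}),$$
and define $\mathrm{Log}_G$ likewise. Let $\iota_G$ be the gluing map to $K$. A **tautological polynomial** is a polynomial in the classes $\psi_h$, $\mathrm{ev}_h^*D_j$ and $\pi_{v*}(f^*D_j^2)$, where $\pi_v$ is the universal curve at $v$.

**Theorem B.** *There are tautological polynomials $P_G$ such that, for every $(X|D)$ and $\Lambda$,*
$$\mathrm{Log}_\Lambda(X|D)=\mathrm{Orb}_\Lambda(X|D)+\sum_{G:\,E(G)\ne\emptyset}\frac{1}{|\mathrm{Aut}\,G|}\,\iota_{G*}\big(P_G\cap\mathrm{Orb}_G\big)\quad\text{in }A_*(K).\tag{1}$$
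*Each $P_G$ is computed by a finite algorithm. It depends only on the combinatorics of $G$ and the integers $D_j\cdot\beta_v$. There is a formula of the same shape with $\mathrm{Log}$ and $\mathrm{Orb}$ exchanged. Both hold equivariantly for any torus acting on $X$ and preserving each $D_j$.*

Tropical types below have target $\mathbb R_{\ge0}^k$. They are the usual types when the $D_I$ are connected.

**Theorem C.** *The pushforward to $K$ of each of the following is a universal, effectively computable sum $\sum_G\iota_{G*}(Q_G\cap\mathrm{Log}_G)$ with $Q_G$ tautological. The same holds with $\mathrm{Orb}_G$ in place of $\mathrm{Log}_G$.*

1. *The virtual class of punctured maps [ACGS] marked by a realisable type. Negative $a_{ij}$ are allowed.*
2. *The virtual class of a closed boundary stratum in any modification of the space of logarithmic stable maps given by subdividing its tropical moduli space, such as the expanded spaces of [R]. It may be capped with Chern classes of piecewise linear functions.*

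This gives the recursive description sought in [CN] at the level of virtual cycles on $K$. It also reduces punctured classes of realisable types to the unpunctured theory of the strata, which is the setting of [MR].

**Corollary D (localisation).** *Let a torus $T$ act on $X$, preserving each $D_j$. The equivariant class $\mathrm{Log}_\Lambda(X|D)$ is given by (1), with each orbifold factor replaced by the constant term in $r$ of*
$$\sum_F\frac{[F]^{\rm vir}}{e_T(N_F^{\rm vir})}.$$
*Here $F$ runs over the fixed loci of twisted stable maps to the multi-root stack of the corresponding stratum.*

We give an algorithm for $P_G$, not a closed expression. Its starting point is the closed formula of Proposition 4.1.

## 2. Universal stacks

We use intersection theory on Artin stacks [K] and virtual pullbacks [M]. For classes $x,y$ on two stacks over a smooth stack $S$, write $x\cdot y=\Delta_S^!(x\times y)$.

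### 2.1 Curves and sections

Let $\mathfrak M$ be Costello's stack [C] of prestable curves whose components are stably labelled by effective classes $\beta_v$ summing to $\beta$. It is smooth, of finite type, and étale over $\mathfrak M_{g,n}$. A stable graph $\Gamma$ gives a finite unramified map $\mathfrak M_\Gamma=\prod_v\mathfrak M_v\to\mathfrak M$.

Let $\mathcal A=[\mathbb A^1/\mathbb G_m]$. Let $\mathfrak S_j\to\mathfrak M$ parametrise a line bundle $L_j$ of multidegree $(D_j\cdot\beta_v)_v$ and a section $s_j$ vanishing at $p_i$ whenever $a_{ij}\ne0$. Put $\mathfrak S=\mathfrak S_1\times_{\mathfrak M}\dots\times_{\mathfrak M}\mathfrak S_k$. Since $X\to\mathcal A^k$ is smooth, the map $\varphi:K\to\mathfrak S$ has a perfect obstruction theory given by $R\pi_*f^*T_X(-\log D)$. Write $\varphi^!$ for its virtual pullback.

### 2.2 Polarisations

Fix an ample bundle $\mathcal O_X(1)$. Let $\mathfrak B\to\mathfrak M$ parametrise line bundles $H$ with the multidegree of $(\omega_{\log}\otimes f^*\mathcal O_X(3))^{c}$. Take $c$ so large that $H$ and all $H\otimes L_j$ are very ample with vanishing $H^1$. Then $\mathfrak B$ is a quotient stack, smooth over $\mathfrak M$.

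The map $\varphi$ lifts to $K\to\mathfrak S\times_{\mathfrak M}\mathfrak B$. The lift has a compatible obstruction theory, coming from the smooth map $X\to\mathcal A^k\times B\mathbb G_m$ given by $D$ and $\mathcal O_X(3c)$. Hence
$$\varphi^!\text{ factors through flat pullback to }\mathfrak S\times_{\mathfrak M}\mathfrak B.\tag{2}$$

We identify classes $x,x'$ on a stack over $\mathfrak M_\Gamma$ if $x\cdot b=x'\cdot b$ for every class $b$ on a finite type quotient stack over $\mathfrak M_\Gamma$. This operational equivalence is compatible with products, Gysin maps and proper pushforward. By (2), $\varphi^!$ respects it. It lets us use the operational identity of [BHPSS].

### 2.3 Logarithmic maps

Let $\mathfrak L_j\to\mathfrak S_j$ and $\mathfrak L\to\mathfrak S$ be the stacks of basic logarithmic maps to $\mathcal A$ and $\mathcal A^k$. We use these standard facts [GS, AW].

* Both morphisms are proper.
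* $\mathfrak L_j$ and $\mathfrak L$ are logarithmically étale over $\mathfrak M$, and $\mathfrak L$ is the fine saturated (fs) fibre product of the $\mathfrak L_j$ over $\mathfrak M$.
* $\mathrm{Log}_\Lambda(X|D)=\varphi^![\mathfrak L]$.

Here and below, proper pushforwards are often suppressed.

A rank one *type* $\tau$ consists of a graph $\Gamma$, a set of *internal* vertices on which $s\equiv0$, and outgoing slopes $w_h$ at the flags. The other vertices are *external*, and there $w_h=\mathrm{ord}_{p_h}s$. The slopes at $v$ sum to $\deg L|_{C_v}$, and $w_{h'}=-w_h$ across an edge.

The cone of the type, also written $\tau$, has coordinates $\ell_e,x_v\ge0$, subject to
$$x_v=0\ \ (v\text{ external}),\qquad x_{v'}=x_v+w_h\ell_e\ \ (e=\{h,h'\}\text{ from }v\text{ to }v').$$
A rank $k$ type is a $k$-tuple of these on one graph, with common $\ell_e$. It is *realisable* if its cone has a point where all $\ell_e$ and all internal $x_v$ are positive.

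For realisable $\tau$, let $V(\tau)$ be the normalised closure in $\mathfrak L\times_{\mathfrak M}\mathfrak M_\Gamma$ of the locus of type $\tau$. Its dimension is $\dim\mathfrak M-\dim\tau$. On $V(\tau)$ there are global piecewise linear functions $\ell_e$ and $x_{hj}$, the latter being the $j$-th coordinate of the vertex carrying $h$. They span the linear functions on $\tau$. Their line bundles have classes
$$c_1(\ell_e)=-\psi_h-\psi_{h'},\qquad c_1(x_{hj})=p_h^*c_1(L_j)+w_{hj}\psi_h.\tag{3}$$

Replacing $L_j$ by $L_j(-\sum_i a_{ij}p_i)$ identifies $\mathfrak L$ with a stack of maps having contact orders zero and shifted degrees. We take this as the definition of $\mathfrak L$ when some $a_{ij}<0$. In that case we use only types whose negative legs lie on vertices internal for the corresponding $j$. Twisting back then still defines a proper map $V(\tau)\to\mathfrak S$.

### 2.4 Boundary classes

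Let $Y$ be a product of stacks of the form $\mathfrak L$ or $\mathfrak L_j$, and let $\widetilde Y\to Y$ be given by a subdivision. Each cone $\omega$ of $\widetilde Y$ has a closed stratum $V(\omega)$, defined as above. A **boundary class** is a linear combination of classes $P\cap[V(\omega)]$, with $P$ a polynomial in the $\psi_h$ and $p_h^*c_1(L_j)$.

The following is the usual toric calculus; compare [J].

**Lemma 2.1.** *The following operations preserve boundary classes, with coefficients determined by the cones:*

1. *capping with $c_1$ of a piecewise linear function;*
2. *Gysin pullback along a finite unramified map that is étale locally a disjoint union of divisors of nonnegative piecewise linear functions, and hence along $\mathfrak M_\Gamma\to\mathfrak M$;*
3. *pushforward to $Y$.*

*Proof.* Given a function $F$ on $V(\omega)$, choose a rational combination $\lambda$ of the $\ell_e$ and $x_{hj}$ that agrees with $F$ on $\omega$. The line bundle of a multiple of $F-\lambda$ has a canonical rational section. Its divisor gives
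$$c_1(F)\cap[V(\omega)]=c_1(\lambda)\cap[V(\omega)]+\sum_{\omega'}\frac{(F-\lambda)(n_{\omega'/\omega})}{|\mathrm{Aut}(\omega'/\omega)|}[V(\omega')].$$
Here $\omega'$ has $\omega$ as a facet and $n_{\omega'/\omega}$ is the primitive normal vector. Together with (3), this proves 1.

For 2, a branch containing $V(\omega)$ contributes the Chern class just computed. The other branches cut $V(\omega)$ in strata $V(\omega')$, weighted by slopes.

For 3, let $\tau$ be the smallest cone of $Y$ containing $\omega$. The map $V(\omega)\to V(\tau)$ is birational if $\dim\omega=\dim\tau$, and has positive-dimensional fibres otherwise. ∎

## 3. The constant term is an ordinary product

**Proposition 3.1.** *The orbifold cycle is polynomial in the $r_j$, and*
$$\mathrm{Orb}_\Lambda(X|D)=\varphi^!\big([\mathfrak L_1]\cdot\ldots\cdot[\mathfrak L_k]\big),$$
*with the product taken over $\mathfrak M$.*

The right side is the naive class of [BNR], who prove this equality in genus zero.

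*Proof.* Let $\mathfrak O_j\to\mathfrak S_j$ be the proper stack of twisted lifts to the $r_j$-th root stack of $\mathcal A$. Define $\mathfrak O\to\mathfrak S$ similarly. These have virtual classes relative to the smooth stacks $\mathfrak T_j$ and $\mathfrak T$ of twisted curves whose isotropy orders divide $r_j$ and $\prod_j r_j$ respectively. The orbifold cycle of $X$ is $\varphi^![\mathfrak O]^{\rm vir}$, as in [ACW].

*Step 1: the product rule* (compare [BNTY]). Locally $\mathfrak T_j\to\mathfrak M$ is a root stack along the nodal divisors [O], so it is flat. By coprimality, partial coarsening defines a finite birational map
$$\mathfrak T\to\mathfrak T_1\times_{\mathfrak M}\dots\times_{\mathfrak M}\mathfrak T_k.$$
Its base change is $\mathfrak O\to\mathfrak O_1\times_{\mathfrak M}\dots\times_{\mathfrak M}\mathfrak O_k$, and the obstruction theory of $\mathfrak O$ is the sum of those of the $\mathfrak O_j$. Virtual pullback commutes with proper pushforward. Therefore $[\mathfrak O]^{\rm vir}=\prod_j[\mathfrak O_j]^{\rm vir}$ on $\mathfrak S$.

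*Step 2: rank one.* By (2), it suffices to show that on $\mathfrak S_j\times_{\mathfrak M}\mathfrak B$ the class $[\mathfrak O_j]^{\rm vir}$ is polynomial for large $r_j$, with constant term $[\mathfrak L_j]$.

For a smooth projective pair with smooth divisor, the orbifold cycle in $A_*(K)$ is polynomial for large $r$, and its constant term is the relative cycle [FWY, Theorem 3.1 and §3.4]. The relative cycle equals the logarithmic one [AMW]. We transfer this statement by an approximation argument modelled on [BHPSS].

Over $\mathfrak S_j\times_{\mathfrak M}\mathfrak B$, consider the vector bundle
$$\pi_*(H\otimes L_j)^{\oplus(N+1)}\oplus\pi_*H^{\oplus(N+1)}.$$
Let $W$ be the open subset where both linear systems are base point free. Its complement has fibrewise codimension at least $N$. So for large $N$, flat pullback to $W$ is injective on cycle classes of the relevant dimension.

A point of $W$ gives a stable map to the total space of $\mathcal O(1,-1)$ over $\mathbb P^N\times\mathbb P^N$. Let $X'$ be the projective completion of this line bundle and $D'$ its zero section. Then $W$ is étale over the space $K$ for $(X'|D')$.

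On the total space, $T_{X'}(-\log D')$ is a quotient of $\mathcal O(1,0)^{N+1}\oplus\mathcal O(0,1)^{N+1}$. So $W\to\mathfrak S_j$ is unobstructed, and its virtual pullback is flat pullback. The orbifold and logarithmic cycles of $(X'|D')$ thus restrict on $W$ to the flat pullbacks of $[\mathfrak O_j]^{\rm vir}$ and $[\mathfrak L_j]$. The theorem for $(X'|D')$ and injectivity finish the proof. ∎

## 4. The logarithmic diagonal

Let $\mathfrak M^{(m)}$ be the smooth stack of curves with $m$ distinct ordered nodes, and let $\Delta_m$ be its diagonal.

Let $U\to\mathfrak M\times\mathfrak M$ be the étale space of the constructible sheaf of partial matchings between the nodes of the two curves. The diagonal lifts to $U$ by the identity matching. Each matched pair of nodes gives an ideal $(t_e,t'_e)$ generated by its smoothing parameters. Blow up the product of these ideals to obtain a smooth stack $\widetilde U$.

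The diagonal lifts further to a strict morphism $\mathfrak M\to\widetilde U$. Write $\Delta_{\log}^!$ for its Gysin map. Since this morphism is strict, ordinary base change along it computes fs base change along the diagonal of $\mathfrak M$.

Let $\widetilde Y\to\mathfrak M\times\mathfrak M$ be logarithmically étale. Suppose that on each of its cones, each edge length $\ell$ of the first curve is comparable with each edge length $\ell'$ of the second. Then $\widetilde Y\times_{\mathfrak M^2}U$ maps to $\widetilde U$.

The base change of $\mathfrak M^{(m)}\times\mathfrak M^{(m)}$ to $\widetilde Y$ is locally cut out by the $m$ divisors
$$\mu_i=\min(\ell_{e_i},\ell'_{e'_i}).$$
Write $\mu_1\cdots\mu_m\cap(-)$ for the resulting Gysin map. It is a composite of operations from Lemma 2.1(2).

**Proposition 4.1.** *For any class $\alpha$ on a stack $Z$ over $\widetilde Y$,*
$$\Delta^!_{\log}\alpha=\sum_{m\ge0}\frac{(-1)^m}{m!}\,\Delta_m^!(\mu_1\cdots\mu_m\cap\alpha)\quad\text{in }A_*(Z\times_{\mathfrak M^2}\mathfrak M).$$

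*Proof.* Each term is the product over the smooth stack $\widetilde U$ of $\alpha$ with the corresponding term for $[\widetilde U]$. So we may take $\alpha=[\widetilde U]$. We prove this case as an equality of cycles, which can be checked in a smooth chart.

Take coordinates $(t_e,y)$ and $(t'_e,y')$ on the two factors. On $\widetilde U$ we have $t_e-t_e'=z_e\sigma_e$, where $z_e$ cuts out the exceptional divisor. For a set $R$ of nodes put
$$W_R=\{z_e=0\ (e\in R),\quad\sigma_e=0\ (e\notin R),\quad y=y'\}.$$
The branch of the $m$-th term indexed by a set $S$ of $m$ nodes is cut out by
$$z_e=0\ (e\in S),\qquad z_e\sigma_e=0\ (e\notin S),\qquad y=y'.$$
This is reduced of the expected dimension, with cycle $\sum_{R\supseteq S}[W_R]$. The alternating sum over $S$ is $[W_\emptyset]$, the lifted diagonal. ∎

## 5. Splitting the strata in rank one

We first define universal versions of the classes $\mathrm{Orb}_G$. Take $k=1$ and a stratified graph $G$. Call $v$ internal if $I_v=\{1\}$, and external otherwise. The vertex classes are as follows.

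* For $v$ internal, take the fundamental class of the Picard stack, with $s=0$.
* For $v$ external, take the class of the closure of the locus $(C,\mathcal O(\sum w_hp_h),1)$ with $C$ smooth.

Glue these along each edge $\{h,h'\}$, using $\Delta^!_{B\mathbb G_m}$ if $I_h=I_{h'}=\{1\}$ and $\Delta^!_{\mathcal A}$ otherwise. Call the result $S_G$.

For general $k$, a stratified graph is a $k$-tuple of rank one stratified graphs $G_j$ on a common graph $\Gamma$. Put $S_G=\prod_jS_{G_j}$, with the product over $\mathfrak M_\Gamma$.

A class on $\mathfrak S\times_{\mathfrak M}\mathfrak M_\Gamma$ is **standard** if it is a sum of classes $P\cap S_G$, where $G$ contracts to $\Gamma$ and $P$ is tautological, with $c_1(L_j)$ in place of $f^*D_j$. We keep track of supports: when expanding a class on which $s_j$ vanishes along the subcurve at a vertex, we use only $G$ with the same vanishing.

Gluing legs preserves standard classes. The only point to check is that $\Delta^!_{\mathcal A}=p_h^*c_1(L)\cdot\Delta^!_{B\mathbb G_m}$ when both legs evaluate to $B\mathbb G_m$. This is the excess intersection formula.

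**Proposition 5.1.** *For each realisable rank one type $\tau$, the pushforward of $[V(\tau)]$ is standard.*

*Proof.* Call an edge *horizontal* if its slope is zero. Cutting all other edges divides $\Gamma$ into *pieces*, each entirely internal or entirely external.

Let $Z_\tau$ be the closure of the following locus. The dual graph is $\Gamma$, and on each piece $L\cong\mathcal O(\sum w_hp_h)$. The section $s$ is zero on internal pieces and is the canonical section on external pieces.

We first compute the map $V(\tau)\to Z_\tau$. Fix $(C,L,s)$ with $L|_{C_v}\cong\mathcal O(\sum w_hp_h)$ for each $v$. Choose such isomorphisms, using $s$ at external vertices, and choose coordinates at the nodes. The gluing of $L$ is then given by constants $c_e\in\mathbb C^*$. A logarithmic enhancement of type $\tau$ is a solution in $\mathbb C^*$ of
$$s_{v'}=c_e\,s_v\,t_e^{w_h},\qquad s_v=1\text{ for external }v,$$
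taken modulo the torus $T_\tau$ of the cone.

The equation of a non-horizontal edge can always be solved for $t_e$, so the image of $V(\tau)$ is $Z_\tau$. The solutions form a torsor under the diagonalisable group obtained by setting all $c_e=1$. This group has identity component $T_\tau$. So $[V(\tau)]$ pushes forward to $m_\tau[Z_\tau]$, where $m_\tau$ is the number of components of the group. If all edges are horizontal, then $m_\tau=1$.

We prove that $[Z_\tau]$ is standard for all numerical data at once. The induction is on the maximal number of nodes of a curve in $\mathfrak M$. Cutting an edge lowers this number for each resulting connected curve.

*Case 1: no edges.* If the vertex is external, $[Z_\tau]$ is standard by definition. If it is internal, $Z_\tau$ is the closure of the Abel–Jacobi section in the Picard stack. By the main theorem of [BHPSS], its operational class is given by Pixton's formula. That formula is a universal sum over graphs of polynomials in $\psi_h$, $p_h^*c_1(L)$ and $\pi_*(c_1(L)^2)$. It is therefore standard, with all vertices internal.

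*Case 2: a non-horizontal edge exists.* Cut all such edges. The gluing of $L$ there is unconstrained, so $[Z_\tau]$ is obtained from the classes of the pieces by $\Delta^!_{B\mathbb G_m}$. Apply the induction hypothesis.

*Case 3: all edges are horizontal.* Cut one edge $e=\{h,h'\}$ to obtain a possibly disconnected type $\tau'$. If $e$ is internal and separating, the gluing is again unconstrained and we conclude as in Case 2.

Otherwise $x_h=x_{h'}$ on the cone $\tau'$. Let $\widetilde V\to V(\tau')$ be the birational modification that makes $\mu=\min(x_h,x_{h'})$ linear on cones. We claim that
$$[Z_\tau]=\Delta^!_{\mathcal A}[Z_{\tau'}]-\Delta^!_{B\mathbb G_m}\big(\mu\cap[\widetilde V]\big).\tag{4}$$

Let $\mathcal T\to\widetilde V$ be the $\mathbb G_m$-torsor of isomorphisms $\lambda:L|_{p_h}\to L|_{p_{h'}}$. Then $\Delta_{B\mathbb G_m}^!$ is flat pullback to $\mathcal T$. The map $\Delta^!_{\mathcal A}$ is this pullback followed by intersection with the pseudo-divisor $\lambda s(p_h)-s(p_{h'})$.

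Write $1_F$ for the canonical section associated with a function $F\ge0$. Then
$$\lambda s(p_h)-s(p_{h'})=1_\mu\cdot\sigma,\qquad\sigma=\lambda\,1_{x_h-\mu}-1_{x_{h'}-\mu}.$$
At each point, at least one of the two terms of $\sigma$ is a unit. So $\sigma=0$ forces both to be units and determines $\lambda$. Thus $\{\sigma=0\}$ is isomorphic to the dense open subset of $\widetilde V$ where $x_h=x_{h'}$. It maps properly and birationally onto $Z_\tau$. Additivity of pseudo-divisors gives (4).

By Lemma 2.1, $\mu\cap[\widetilde V]$ pushes forward to a boundary class for the cut curve, in which $h$ and $h'$ lie on internal vertices. By induction, both terms of (4) are standard. ∎

**Corollary 5.2.** *Rank one standard classes remain standard under Gysin pullback along $\mathfrak M_{\Gamma'}\to\mathfrak M_\Gamma$. A product over $\mathfrak M_\Gamma$ of rank one standard classes, one for each $j$, is standard.*

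*Proof.* By the excess intersection formula for boundary strata [GP2, Appendix A], the first claim reduces to a single vertex class. For an internal vertex it is immediate. For an external vertex it follows from Lemma 2.1 and Proposition 5.1.

For the second claim, use descending induction on $|E(\Gamma)|$. If every factor is of the form $P\cap S_{G_j}$ with $G_j$ on $\Gamma$ itself, the product is standard by definition. Otherwise some factor is pushed forward from a larger graph $\Gamma'$. The projection formula and the first claim turn the product into a product of standard classes over $\mathfrak M_{\Gamma'}$. ∎

## 6. Proofs of Theorems B and C

**Proposition 6.1.** *For each realisable type $\tau=(\tau_1,\dots,\tau_k)$, the pushforward of $[V(\tau)]$ is standard. Moreover, $[\mathfrak L]-\prod_j[\mathfrak L_j]$ is a standard class involving only graphs with at least one edge.*

*Proof.* Let $Y=\mathfrak L_1\times\dots\times\mathfrak L_k$ be the absolute product. Let $\widetilde Y\to Y$ be the subdivision that totally orders the edge lengths of all $k$ curves. The cone $\tau\subset\prod_j\tau_j$ is cut out by equalities of edge lengths, so it is a union of cones of $\widetilde Y$. Choose one such cone $\omega$ with $\dim\omega=\dim\tau$.

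The fs base change $\widetilde{\mathfrak L}$ of $\widetilde Y$ along the diagonal $\mathfrak M\to\mathfrak M^k$ is a logarithmic modification of $\mathfrak L$. The map $\widetilde{\mathfrak L}\to\widetilde Y$ is strict and both stacks are logarithmically smooth, so it is transverse to all strata.

Apply $\Delta^!_{\log}$ to $[V(\omega)]$ for each of the pairs $(1,2),\dots,(1,k)$. By transversality, the result is the fundamental class of $V(\omega)\times_{\widetilde Y}\widetilde{\mathfrak L}$. Restrict to the open and closed locus where the $k$ markings of the curve by $\Gamma$ agree. This locus maps birationally onto $V(\tau)$.

Now expand each $\Delta_{\log}^!$ by Proposition 4.1. In each term, first perform all intersections with the divisors $\mu$, and then push forward to $Y$. Both steps commute with the maps $\Delta^!_m$. By Lemma 2.1 we obtain a sum of terms
$$\Delta^!_{m_2}\cdots\Delta^!_{m_k}\big(P\cap[V(\tau'_1)]\times\dots\times[V(\tau'_k)]\big).\tag{5}$$
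Here $\tau_j'$ is a rank one type on a graph $\Gamma_j$. The map $\Delta_{m_j}$ identifies the first curve with the $j$-th, matching $m_j$ specified edges.

The base change of these diagonals to $\prod_j\mathfrak M_{\Gamma_j}$ is a disjoint union of stacks $\mathfrak M_{\Gamma'}$. They are indexed by the generic common degenerations of the $\Gamma_j$ that respect the matchings [GP2, Appendix A]. The agreement of the $\Gamma$-markings selects some of these components.

If an edge of $\Gamma'$ belongs to $b$ of the graphs $\Gamma_j$ and is matched $b'$ times, it contributes the excess factor $(-\psi_h-\psi_{h'})^{b-1-b'}$. So on each component, (5) is a tautological polynomial times the product over $\mathfrak M_{\Gamma'}$ of the Gysin pullbacks of the $[V(\tau_j')]$. This is standard by Proposition 5.1 and Corollary 5.2.

For the trivial type, $V(\tau)=\mathfrak L$. The term with all $m_j=0$ is $\prod_j[\mathfrak L_j]$, and every other term has a distinguished edge. ∎

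**Lemma 6.2.** $\varphi^!S_G=\mathrm{Orb}_G$.

*Proof.* Put $\mathcal A_I=B\mathbb G_m^I\times\mathcal A^{I^c}$, so that $D_I=X\times_{\mathcal A^k}\mathcal A_I$. There is an exact sequence
$$0\to\mathcal O^{I}\to T_X(-\log D)|_{D_I}\to T_{D_I}(-\log\partial D_I)\to0.$$
The Picard stack is smooth over $\mathfrak M_v$ with tangent complex $R\pi_*\mathcal O[1]$. The sequence therefore gives a compatible triple of obstruction theories. With Proposition 3.1 for $(D_{I_v}|\partial D_{I_v})$, this proves the lemma for a single vertex.

At an edge, put $I=I_h\cap I_{h'}$ and factor the diagonal as
$$D_I\to D_I\times_{\mathcal A_I}D_I\to D_I\times D_I.$$
The second map is a smooth base change of $\Delta_{\mathcal A_I}$, which is the gluing used in $S_G$. The first is a regular embedding with normal bundle $T_X(-\log D)|_{D_I}$. This is the node term in the normalisation sequence for $R\pi_*f^*T_X(-\log D)$. Functoriality of virtual pullback gives the lemma. ∎

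*Proof of Theorem B and Corollary D.* Apply $\varphi^!$ to Proposition 6.1. Proposition 3.1 and Lemma 6.2 give (1).

Every step was a finite operation on graphs and cones. The only choices were the function $\lambda$ in Lemma 2.1, the edge in Case 3, and the cone $\omega$. Fix these once for each isomorphism class of numerical data, averaging over automorphisms. The coefficient of $G$ then involves only contractions of $G$ and their subgraphs. It sees the $\beta_v$ only through the integers $D_j\cdot\beta_v$.

To invert (1), solve for $\mathrm{Orb}_\Lambda$ and substitute inductively at the vertices. The maximal number of nodes drops at each step. A graph sum of graph sums is again a graph sum, by the excess intersection formula for the diagonals of the $D_I$.

If a torus $T$ acts, the map $X\to\mathcal A^k$ is invariant. So $\varphi$ descends to $[K/T]\to\mathfrak S\times BT$ with the same obstruction theory, and (2) holds once $\mathcal O_X(1)$ is linearised. The same universal identities thus give the equivariant formulas. Corollary D follows by applying virtual localisation [GP1] at each vertex. ∎

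*Proof of Theorem C.* For realisable $\tau$, the stack of punctured maps to $\mathcal A^k$ marked by $\tau$ is reduced and pure-dimensional, and the maps of type exactly $\tau$ are dense in it [ACGS]. After the twist of §2.3, this dense stratum is the open stratum of $V(\tau)$. So the punctured virtual class pushes forward to $\varphi^![V(\tau)]$.

By Lemma 2.1, the classes in part 2 are sums of classes $\varphi^!(P\cap[V(\tau)])$. A change of lattice in the subdivision only changes the coefficients.

In both cases, Proposition 6.1 and Lemma 6.2 give a graph sum in the $\mathrm{Orb}_G$. The inverse of (1) converts it into one in the $\mathrm{Log}_G$. ∎

## 7. Proof of Theorem A

The source of the discrepancy is the failure of multiplicativity of double ramification cycles along curves with two components meeting twice [HPS]. We show that one such contribution survives every blowup of the target.

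Let $\Sigma$ be the fan of $X^\dagger$, with primitive ray generators $n_\rho$. Let $\mathfrak N$ be the ordinary fibre product of the $\mathfrak L_\rho$ over $\mathfrak M$, with class $[\mathfrak N]^{\rm vir}=\prod_\rho[\mathfrak L_\rho]$. By Proposition 3.1,
$$\mathrm{Orb}_\Lambda(X^\dagger|D^\dagger)-\mathrm{Log}_\Lambda(X^\dagger|D^\dagger)=\varphi^!\big([\mathfrak N]^{\rm vir}-[\mathfrak L]\big).\tag{6}$$
Choose the two point conditions in the open orbits of their divisors. Imposing them on (6) and pushing forward gives a class $\xi\in A^2(\overline M_{1,6})$.

We may compute $\xi$ on the open substack $\mathfrak N^\circ$ defined by three conditions:

* the curve maps to $[X^\dagger/\mathbb G_m^2]\subset\mathcal A^k$;
* for $i=1,2$, the only section vanishing at $p_i$ is the one for the ray of $u_i$;
* the stabilised curve has at most two nodes.

### 7.1 Chains

Consider a point of $\mathfrak N$ satisfying the first condition. Each vertex, edge and flag has a cone $\sigma_v,\sigma_e,\sigma_h\in\Sigma$, spanned by the rays whose sections vanish there. Write $d_v=\dim\sigma_v$ and $d_e=\dim\sigma_e$. The cone of an edge is spanned by the cones of its endpoints.

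Each flag has a slope $u_h=\sum_{\rho\subset\sigma_h}w_{h\rho}n_\rho$, and $w_{h\rho}>0$ if $\rho\subset\sigma_h$ but $\rho\not\subset\sigma_v$. The slopes at each vertex sum to zero, because $\sum_\rho(D_\rho\cdot\beta_v)n_\rho=0$.

Stability excludes univalent rational vertices. A bivalent rational vertex has slopes $\pm u\ne0$, and its cone is either the origin or a ray transverse to $u$. In every other case its class $\beta_v$ would be zero.

So the graph is obtained from the stable graph by subdividing edges and legs into *chains* of constant slope. Legs 5 and 6 are not subdivided, so $\psi_5$ and $\psi_6$ are pulled back from $\overline M_{1,6}$. We need two facts about chains.

**(a)** An edge of slope $u$ leaving a vertex at the origin ends at a vertex whose cone contains $u$ in its relative interior. That vertex is therefore stable.

**(b)** An edge between vertices on adjacent rays $\rho,\rho'$ has slope $u=-b\,n_\rho+b'n_{\rho'}$ with $b,b'>0$. So $n_\rho\wedge u$, $n_{\rho'}\wedge u$ and $n_\rho\wedge n_{\rho'}$ have the same sign. A chain of such edges therefore turns monotonically inside an open half-plane bounded by $\mathbb Ru$. Its slope is a strictly positive combination of its last ray and the negative of its first ray.

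On $\mathfrak N^\circ$, the vertex carrying leg $i\in\{1,2\}$ lies at the origin or on the ray of $u_i$. By (a), the stable vertex carrying that leg has its cone in the line $\mathbb Ru_i$.

### 7.2 The components of $\mathfrak N^\circ$

Fix types $(\tau_\rho)$ on a graph with edge set $E$. The open stratum of $\tau_\rho$ is smooth over $\mathfrak M_\Gamma$ of relative dimension $|E|-\dim\tau_\rho$. Counting variables and equations gives
$$\dim\tau_\rho\ge|E|+\#\{v:\rho\subset\sigma_v\}-\#\{e:\rho\subset\sigma_e\}.$$
So the corresponding stratum of $\mathfrak N^\circ$ has dimension at most $\dim\mathfrak M-c$, where
$$c=\sum_vd_v+\sum_e(1-d_e).$$

We find all strata with $c\le0$. For a chain, let $c'$ be the contribution of its edges and bivalent vertices. Then:

* a leg chain has $c'=0$;
* a single edge has $c'=1-d_e$;
* a longer edge chain avoiding the origin has $c'=-1$.

*Bridges.* The slope $u$ of a bridge from $v$ to $v'$ is a sum of some of the $u_i$. So either $u=0$ or both $\pm u$ lie on rays of $\Sigma$. By (a), a bridge through the origin has $c'=0$, and a bridge ending at the origin has $c'\ge0$. Hence $d_{v'}+c'\ge0$ always, and $d_{v'}+c'=1$ if $d_v=0$.

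*Trees.* Rooting at any vertex shows that $c\ge1$ for a stable tree with at least one edge. If the stable graph has no edges, its vertex lies in $\mathbb Ru_1\cap\mathbb Ru_2=0$, and the type is trivial.

*Loops.* A loop at $v$ cannot pass through the origin, by (a). If it is a single edge, then $d_v+c'=1$. Otherwise $d_v\ne0$ by (a) and $d_v\neq1$ by (b), so again $d_v+c'\ge1$. Rooting at $v$ gives $c\ge1$.

*Two vertices $v,v'$ joined by two chains.* The two slopes from $v$ to $v'$ sum to the total slope of the legs at $v'$.

If $d_v=0$, both chains are single edges with slopes in the relative interior of $\sigma_{v'}$. Their sum is zero or lies on a ray, so $d_{v'}\le1$ and $c=2-d_{v'}\ge1$. The case $d_{v'}=0$ is symmetric.

Otherwise legs 1 and 2 lie on different vertices. Say leg 1 is at $v$, on the ray $(\epsilon_1,0)$, and leg 2 is at $v'$, on the ray $(0,\epsilon_2)$, with $\epsilon_i=\pm1$. By (a), neither chain passes through the origin. By (b), each slope has the form $(-\epsilon_1b,\epsilon_2b')$ with integers $b,b'\ge1$.

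The sum of these slopes is $u_2$ plus some of $u_3,u_4$, and both its coordinates are nonzero. It must be $u_2+u_3=(-2,2)$. This forces the following configuration:

> The vertex $v$ lies on the ray $(1,0)$ and carries legs 1 and 4. The vertex $v'$ lies on the ray $(0,1)$ and carries legs 2 and 3. Both chains have slope $(-1,1)$. There is one bivalent vertex wherever an edge or leg crosses a ray.

Placing legs 5 and 6 gives four such *exceptional* strata. Each has dimension $\dim\mathfrak M$, since $c=0$ and the equations of each $\tau_\rho$ involve distinct edge lengths. On $\mathfrak N^\circ$, the class $[\mathfrak N]^{\rm vir}-[\mathfrak L]$ is therefore supported on the exceptional strata.

### 7.3 The multiplicity

Near an exceptional stratum, the basic monoid of $\mathfrak L_\rho$ is obtained by saturation from the relations $x_z=|w_{h\rho}|\ell_e$. Here $z$ runs over the vertices on $\rho$, and $h\in e$ over the half-edges at $z$. So $\mathfrak L_\rho$ is locally the normalisation of the complete intersection
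$$s_z=\lambda_h\,t_e^{|w_{h\rho}|},\qquad s_z\in\mathbb A^1,\quad\lambda_h\in\mathbb G_m,\tag{7}$$
taken modulo one $\mathbb G_m$ for each $z$.

At $t=0$ the $\lambda_h$ are the gluing parameters of $L_\rho$. Thus the locus $t=0$ in the fibre product of the models (7) is the image $Z\subset\mathfrak S$ of the exceptional stratum. The coefficient $M$ of $[Z]$ in $[\mathfrak N]^{\rm vir}$ is the multiplicity of the isolated solution $s=t=0$ of all the equations (7), for general $\lambda$.

These equations are weighted homogeneous. To obtain weights, draw the configuration with straight lines, placing $v$ at $(1,0)$ and $v'$ at $(0,1)$. Give $t_e$ the weight $\ell_e$. Give $s_z$ the weight $x_z$, where $z$ sits at $x_zn_\rho$. The weighted Bézout formula gives
$$M=\frac{\prod_zx_z^{\,\mathrm{val}(z)-1}}{\prod_e\ell_e},$$
where $\mathrm{val}$ counts edges but not legs.

Consider a chain of slope $u$ through ray generators $n_0,\dots,n_p$, and put $\delta_i=|u\wedge n_i|$. The product $J=x_i\delta_i$ is constant along the chain, and the edge from $i$ to $i+1$ has length $J/(\delta_i\delta_{i+1})$.

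A leg chain therefore contributes $\delta_1\cdots\delta_p$ to $M$. A chain in the cycle contributes $(\delta_0\delta_p/J)\,\delta_1\cdots\delta_{p-1}$, and there $\delta_0=\delta_p=J=1$. Since $x_v=x_{v'}=1$,
$$M=\prod_{z\ \rm bivalent}\delta_z.\tag{8}$$

### 7.4 The contribution

A lift of $C\to[X^\dagger/\mathbb G_m^2]$ to $X^\dagger$ is a trivialisation of a $\mathbb G_m^2$-torsor on $C$. Over $Z$ this torsor has multidegree zero, so it is classified by its monodromy around the cycle.

Rescaling the gluing of $L_{(1,0)}$ or $L_{(0,1)}$ at one node of the cycle rescales the corresponding coordinate of the monodromy. Trivial monodromy is thus a smooth condition of codimension two on the smooth stack $Z$. Hence $F=K\times_{\mathfrak S}Z$ is smooth of the expected dimension, and $\varphi^![Z]=[F]$.

The torus $\mathbb G_m^2$ acts on $F$, and acts simply transitively on the product of the open orbits containing $f(p_1)$ and $f(p_2)$. So the two point conditions cut out a smooth substack $F'\subset F$ transversely.

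A map in $F'$ is determined by the pointed rational curves $C_v$ and $C_{v'}$, which are arbitrary. Indeed, each maps to a boundary $\mathbb P^1$ with prescribed zeros, prescribed poles and one prescribed value. Each bivalent component is a totally ramified cover of degree $\delta_z$ of a boundary curve, with automorphism group of order $\delta_z$.

So $F'$ maps with degree $1/\prod_z\delta_z$ onto an open boundary stratum of $\overline M_{1,6}$. This cancels (8), and we obtain
$$\xi=[B_{145|236}]+[B_{146|235}]+[B_{1456|23}]+[B_{14|2356}].$$
Here $B_{S|S'}$ is the closure of the locus of two rational curves meeting at two nodes, with markings $S$ and $S'$.

Each of the first two strata is the degree two image of $\overline M_{0,5}\times\overline M_{0,5}$, so $\psi_5^2\psi_6^2$ has degree $1/2$ on each. It vanishes on the other two for dimension reasons. Therefore
$$\int\psi_5^2\psi_6^2\cap\xi=1.$$

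Finally, the logarithmic invariants of $X^\dagger$ and $X$ with insertion $\gamma$ agree by birational invariance [AW], since $\psi_5$ and $\psi_6$ are pulled back from $\overline M_{1,6}$. This proves Theorem A. ∎
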